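\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ds}{\delta_*}

\title{The Least Distortion of a Non-Contractible Subspace of $\R^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how small the distortion of a compact Euclidean subspace can be if the subspace is not contractible. Gromov proved the lower bound $\pi/(2\sqrt2)$, while the best known examples have distortion above $\sqrt2$. We show that Gromov's constant is sharp. More precisely, the least distortion of a non-contractible compact subspace of $\R^N$ exceeds $\pi/(2\sqrt2)$ by an amount between $c/(\log N)^2$ and $C/\log N$. The lower estimate improves the classical one, of order $1/N$, and is proved by averaging finite samples along intrinsic geodesics. We also construct convex $k$-spheres in $\R^{k+1}$ of distortion less than $1.3$ for all large $k$, which answers a question of Baader, Studer and Z\"ust. No embedded $k$-sphere in $\R^{k+1}$ has distortion less than $1.149$.
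\end{abstract}

\section{Introduction}

A subset $X$ of Euclidean space carries two metrics: the length of the chord between two points, and the length of the shortest path joining them in $X$. The largest ratio of the second to the first is the \emph{distortion} $\delta(X)$. It equals one for convex sets, and a set cannot acquire topology without paying for it in distortion. Gromov showed that a compact set with
\[
\delta(X)<\ds:=\frac{\pi}{2\sqrt2}=1.1107\ldots
\]
is contractible, whatever the ambient dimension; see \cite[Section 1.14 and Appendix A]{Gromov}. The number $\ds$ is the distortion of a quarter circle, which is itself contractible, so the proof does not point to an extremal example. In this work we study the true threshold
\[
t_N:=\inf\{\delta(X) : X\subset\R^N\text{ is nonempty, compact and not contractible}\}
\]
and determine its limit as $N\to\infty$.

Distortion also controls topology in shape reconstruction. Fasy, Komendarczyk, Majhi and Wenk \cite{FKMW} recover the topology of $X$ by turning Euclidean proximity of sample points into intrinsic proximity, at the price of a factor $\delta(X)$ in scale, and by gluing the local comparisons with partitions of unity. They need a positive convexity radius to return to a small scale. Our lower bound makes a similar passage, but measures the scale of a weighted sample by its standard deviation. The price then drops to $\delta(X)/\ds$. Near the threshold the passage can therefore be repeated many times, and the repetition takes the place of the convexity radius.

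\subsection{Review of Related Works}

Table~\ref{tab} compares the best earlier bounds known to us with those proved here.

\begin{table}[ht]
\centering\small
\caption{Bounds on the least distortion in three classes of compact sets.}\label{tab}
\medskip
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Source}&\textbf{Class}&\textbf{Bound}\\ \hline
Gromov, Pansu \cite{Gromov}&non-contractible, in $\R^N$&$\ge\ds+c/N$\\
Baader et al.\ \cite{BSZ}&non-contractible, in $\R^N$&$\le\sqrt{2+2/(N-1)}$\\
Gromov, Pansu \cite{Gromov}&$k$-spheres in $\R^{k+1}$&$\ge\ds+c/k$\\
Baader et al.\ \cite{BSZ}&convex $k$-spheres in $\R^{k+1}$&$\le\sqrt{2+2/k}$\\ \hline
Theorem~\ref{thm:ext}&non-contractible, in $\R^N$&$\ge\ds+c/(\log N)^2$\\
Theorem~\ref{thm:sharp}&non-contractible, in $\R^N$&$\le\ds+C/\log N$\\
Theorem~\ref{thm:sphere}&convex $k$-spheres in $\R^{k+1}$, $k$ large&$<1.3$\\
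Theorem~\ref{thm:sep}&$k$-spheres in $\R^{k+1}$&$>1.149$\\
Theorem~\ref{thm:sep}&convex $k$-spheres in $\R^{k+1}$&$>1.262$\\ \hline
\end{tabular}
\end{table}

\paragraph{Distortion and Contractibility.}
The classical argument examines a critical point of the distance function to $X$. The nearest points of $X$ surround such a point, so two of them are seen at an angle of at least $\alpha_N=\arccos(-1/N)$. A path between them must avoid the empty ball. This gives $t_N\ge\alpha_N/(2\sin(\alpha_N/2))$, which exceeds $\ds$ by a term of order $1/N$. In low degrees more is true: distortion below $\pi/2$ forces a compact set to be simply connected \cite[Section 1.14]{Gromov}. Much of the later work on distortion concerns knots; see for example \cite{Pardon}.

\paragraph{Spheres.}
Gromov \cite[Chapter 9]{Filling} observed that the surface of a tall cone has smaller distortion than the round $2$-sphere. Baader, Studer and Z\"ust \cite{BSZ} computed that the boundary of the regular $(k+1)$-simplex has distortion $\sqrt{2+2/k}$. They posed three questions. What is the least distortion of a $k$-sphere in $\R^{k+1}$? Does the least distortion of a $k$-sphere depend on the codimension? Can a sphere, in any codimension, have distortion $\sqrt2$ or less?

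\paragraph{Samples and Measures.}
Besides the comparison described above, \cite{FKMW} approximates the length metric by chains that may jump off $X$ for short distances. This device was developed in \cite{KMT}, and it resembles the gap-filling argument we use to bound the distortion of our examples. Treating the points of a complex on $X$ as probability measures on $X$ follows \cite{AAF}. Our averaging operator turns out to be a perturbation of Kac's collision operator \cite{Kac}. We control it with Tanaka's coupling \cite{Tanaka} and Lindeberg's replacement argument \cite{Lindeberg}.

\subsection{Our Contribution}

Our main result is that there are constants $c,C>0$ such that
\begin{equation}\label{eq:main}
\frac{\pi}{2\sqrt2}+\frac{c}{(\log N)^2}\ \le\ t_N\ \le\ \frac{\pi}{2\sqrt2}+\frac{C}{\log N}\qquad\text{for all }N\ge2 .
\end{equation}
In particular, Gromov's constant cannot be increased.

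Section~\ref{sec:prelim} collects elementary facts about paths. Section~\ref{sec:lower} proves the lower bound in \eqref{eq:main} through an extension theorem (Theorem~\ref{thm:ext}). That theorem also shows that distortion at most $\ds+c/(\log n)^2$ forces $(n-1)$-connectedness in every ambient dimension.

Section~\ref{sec:upper} proves the upper bound by constructing sets of small distortion with the homotopy type of a sphere (Theorem~\ref{thm:sharp}).

Section~\ref{sec:spheres} treats embedded spheres. Theorem~\ref{thm:sphere} answers the third question of \cite{BSZ} affirmatively, already for convex hypersurfaces. Theorem~\ref{thm:sep} shows that hypersurfaces stay a definite amount above $\ds$. This answers the second question affirmatively when spheres are taken up to homotopy equivalence (Corollary~\ref{cor:codim}).

\section{Notation and Background}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm and $z_+$ for the coordinatewise positive part of $z$. Logarithms are natural. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

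\subsection{Distortion, Paths with Gaps}

\begin{definition}[Distortion]
For $X\subseteq\R^N$, let $d_L(x,y)\in[0,\infty]$ be the infimum of the lengths of the paths in $X$ from $x$ to $y$. The \emph{distortion} of $X$ is $\delta(X)=\sup_{x\ne y}d_L(x,y)/|x-y|$.
\end{definition}

If $X$ is compact and $\delta(X)$ is finite, shortest paths exist by the Arzel\`a--Ascoli theorem. To bound distortion from above, it is enough to find paths that miss their endpoints slightly. The argument is a standard iteration.

\begin{lemma}[Filling Gaps]\label{lem:gaps}
Let $X\subset\R^N$ be compact, $K\ge1$ and $0\le\xi<1$. Suppose that for all distinct $p,p'\in X$ there is a path in $X$ of length at most $K|p-p'|$, from some $\tilde p$ to some $\tilde p'$, with $|p-\tilde p|+|p'-\tilde p'|\le\xi|p-p'|$. Then $\delta(X)\le K/(1-\xi)$.
\end{lemma}

\begin{proof}
Let $d=|p-p'|$. Apply the hypothesis to $p,p'$, then to the two gaps left over, and so on. After $k$ rounds the paths have total length at most $Kd/(1-\xi)$ and the gaps have total length at most $\xi^kd$. Closing the gaps by segments gives a curve from $p$ to $p'$ within $\xi^kd$ of $X$. Parametrized with constant speed, a subsequence of these curves converges uniformly to a path in $X$. Length is lower semicontinuous, and the claim follows.
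\end{proof}

\subsection{Two Energy Estimates}

The \emph{energy} of an absolutely continuous path $\gamma$ is $\int|\gamma'|^2$. On an interval of length $T$, the squared length of $\gamma$ is at most $T$ times its energy. The constant $\ds$ enters our lower and upper bounds through the following two lemmas, respectively.

\begin{lemma}[Comparison with an Elliptic Arc]\label{lem:wirt}
Let $\gamma:[0,\frac\pi2]\to\R^N$ be a constant-speed path from $x$ to $y$ of length at most $\delta|x-y|$. Put $e(t)=\gamma(t)-x\cos t-y\sin t$. Then
\[
\frac2\pi\int_0^{\pi/2}\bigl(|\gamma|^2+3|e|^2\bigr)\,dt\le\Bigl(\frac{\delta}{\ds}\Bigr)^2\frac{|x-y|^2}{2}+\frac4\pi\ip xy .
\]
\end{lemma}

\begin{proof}
The arc $\gamma_0=\gamma-e$ satisfies $\gamma_0''=-\gamma_0$, and $e$ vanishes at both ends. Integration by parts gives
\[
\int\bigl(|\gamma'|^2-|\gamma|^2\bigr)=-2\ip xy+\int\bigl(|e'|^2-|e|^2\bigr).
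\]
Wirtinger's inequality on $[0,\frac\pi2]$ gives $\int|e'|^2\ge4\int|e|^2$. Finally, $|\gamma'|^2\le(2\delta/\pi)^2|x-y|^2=(\delta/\ds)^2|x-y|^2/2$.
\end{proof}

\begin{lemma}[Interpolation of Squares]\label{lem:mix}
For $a,b\ge0$, the function $r(t)=\sqrt{a^2\cos^2t+b^2\sin^2t}$ has energy $\frac\pi4(a-b)^2$ on $[0,\frac\pi2]$.
\end{lemma}

\begin{proof}
This is immediate if $ab=0$. Otherwise write the curve $(a\cos t,b\sin t)$ in polar coordinates $(r,\varphi)$. Its energy is $\frac\pi4(a^2+b^2)$. Since $r^2\varphi'=ab$, the angular part of the energy is $\int r^2\varphi'^2=\frac\pi2ab$. The rest is $\int r'^2$.
\end{proof}

\section{Contractibility from Small Distortion}\label{sec:lower}

In this section $X\subset\R^N$ is compact with finite distortion $\delta$, and $D(z)$ is the Euclidean distance from $z$ to $X$. We move a point $z$ closer to $X$ in three steps. We replace $z$ by a weighted sample of nearby points of $X$, average that sample repeatedly along geodesics, and take the mean. For a probability measure $\nu$ on $X$, let $b(\nu)$ be its mean and let $\Var\nu=\int|x-b(\nu)|^2d\nu$. Note that $D(b(\nu))^2\le\Var\nu$.

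\subsection{Averaging along Geodesics}

Shortest paths need not depend continuously on their endpoints, so we sample them. Fix a small $\zeta\in(0,\frac1{10})$. On the complement of the diagonal in $X\times X$, choose a locally finite partition of unity $\{\varphi_a\}$ and pairs $(x_a,y_a)$ such that
\[
|x-x_a|+|y-y_a|<\zeta|x-y|\quad\text{whenever }\varphi_a(x,y)>0 .
\]
Let $\gamma_a:[0,\frac\pi2]\to X$ be a constant-speed shortest path from $x_a$ to $y_a$.

\begin{definition}[Geodesic Average]
Given $\nu$, draw $x$ and $y$ from $\nu$ and draw $t$ uniformly from $[0,\frac\pi2]$, all independently. If $x=y$, put $Z=x$. Otherwise draw an index $a$ with probability $\varphi_a(x,y)$, independently of $t$, and put $Z=\gamma_a(t)$. The law of $Z$ is denoted $\Phi\nu$.
\end{definition}

We always have $|Z-x|\le2\delta|x-y|$. Hence the conditional law of $Z$ depends continuously on $(x,y)$, also at the diagonal, and $\Phi$ is continuous for the weak topology. Moreover, the support of $\Phi\nu$ lies within $2\delta\operatorname{diam}(\operatorname{supp}\nu)$ of the support of $\nu$.

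\begin{lemma}[Variance Inequality]\label{lem:var}
Let $\Lambda>(\delta/\ds)^2$. If $\zeta$ is small enough, then for every $\nu$, with $b=b(\nu)$ and $e=(Z-b)-(x-b)\cos t-(y-b)\sin t$, we have
\[
\Var(\Phi\nu)+3\,\E|e|^2\le\Lambda\Var\nu .
\]
\end{lemma}

\begin{proof}
Translate so that $b=0$, and let $\sigma^2=\Var\nu$. Let $\tilde x,\tilde y$ be the endpoints of the path that produces $Z$; this path is constant if $x=y$. Put $\tilde e=Z-\tilde x\cos t-\tilde y\sin t$. Lemma~\ref{lem:wirt} gives
\[
\E|Z|^2+3\,\E|\tilde e|^2\le(\delta/\ds)^2\,\tfrac12\E|\tilde x-\tilde y|^2+\tfrac4\pi\E\ip{\tilde x}{\tilde y}.
\]
Each of $x-\tilde x$, $y-\tilde y$ and $e-\tilde e$ has $L^2$ norm at most $\sqrt2\zeta\sigma$. Since $\E|x-y|^2=2\sigma^2$ and $\E\ip xy=0$, the right side is $((\delta/\ds)^2+O(\zeta))\sigma^2$, with implied constants depending only on $\delta$. In particular $\E|\tilde e|^2=O(\sigma^2)$, so $\E|e|^2\le\E|\tilde e|^2+O(\zeta)\sigma^2$. It remains to note that $\Var(\Phi\nu)\le\E|Z|^2$.
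\end{proof}

\subsection{Repeated Averaging}

If $\delta<\ds$, the operator $\Phi$ contracts the variance. If $\delta$ is slightly larger, then either the variance drops or the error $e$ is small. Many steps with small errors produce a nearly centrally symmetric measure, and this also forces the mean to be close to $X$. The next two lemmas make these statements precise.

\begin{lemma}[Opposite Points]\label{lem:opp}
If $\delta^2\le\frac54$, then $D(z)\le\frac12|w|+D(z+w)+D(z-w)$ for all $z,w\in\R^N$.
\end{lemma}

\begin{proof}
Let $x,y\in X$ be nearest to $z+w$ and $z-w$, and let $u=D(z+w)+D(z-w)$. A shortest path from $x$ to $y$ contains a point $p$ equidistant from both, and $|p-x|\le\delta|x-y|/2$. By Pythagoras' theorem, $p$ is within $\frac12\sqrt{\delta^2-1}\,|x-y|\le\frac14(2|w|+u)$ of $\frac12(x+y)$. The latter point is within $u/2$ of $z$.
\end{proof}

\begin{lemma}[Near Symmetry of Sums]\label{lem:sym}
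Let $Y_i$ be finitely many independent random vectors of mean zero in a Euclidean space of dimension at most $n$, with $|Y_i|\le2$ and $\E|Y_i|^2\le1$. Let $S=\sum c_iY_i$ with constants $c_i\ge0$. For every $1$-Lipschitz function $f$,
\[
|\E f(S)-\E f(-S)|\le\tfrac1{10}+300\,n\sum c_i^3 .
\]
\end{lemma}

\begin{proof}
Let $g$ be the convolution of $f$ with the centered Gaussian density of covariance $I/(400n)$. Then $|f-g|\le\frac1{20}$. Along a unit direction, place one derivative on $f$ and two on the density. This bounds the third derivative of $g$ by $400n\,\E|G^2-1|\le400n$, where $G$ is a standard normal variable. Now replace $Y_i$ by $-Y_i$, one index at a time. The two vectors have the same first and second moments. By Taylor's theorem, the $i$-th replacement changes the expectation of $g$ by at most $\frac13\cdot400n\,c_i^3\,\E|Y_i|^3\le300nc_i^3$.
\end{proof}

Fix an integer $n\ge1$, and assume for the rest of the section that
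\begin{equation}\label{eq:hyp}
\Bigl(\frac{\delta}{\ds}\Bigr)^2\le1+\frac1{200J^2},\qquad\text{where }J=\lceil7\log n\rceil+50 .
\end{equation}
Then $\delta^2<\frac54$. Choose $\zeta$ so that Lemma~\ref{lem:var} holds with $\Lambda=1+1/(100J^2)$.

\begin{lemma}[Contraction]\label{lem:contract}
Suppose that $\nu$ is supported on at most $n+1$ points of $X$, all lying in a Euclidean ball of radius $r$. Then
\[
D\bigl(b(\Phi^J\nu)\bigr)\le r\sqrt{1-1/(100J)} .
\]
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Let $b_j$ and $\sigma_j^2$ be the mean and variance of $\Phi^j\nu$. Let $e_j$ be the error of Lemma~\ref{lem:var} for this measure, and write $\|\cdot\|$ for the $L^2$ norm. Since $D(b_J)\le\sigma_J$, we may assume $\sigma_J^2>1-1/(100J)$. We have $\sigma_0\le1$, and $\sigma_j^2\le\Lambda^J\le2$ for $j\le J$. Summing the variance inequality gives
\[
3\sum_{j<J}\|e_j\|^2\le\sigma_0^2-\sigma_J^2+2J(\Lambda-1)\le\frac3{100J}.
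\]
By the Cauchy--Schwarz inequality, $\sum_{j<J}\|e_j\|\le\frac1{10}$.

We construct pairs $(W_j,S_j)$ of random vectors of mean zero such that $b_j+W_j$ has law $\Phi^j\nu$. Start with $S_0=W_0$. Given two independent copies $(W_j,S_j)$ and $(W_j',S_j')$, apply the definition of $\Phi$ to $x=b_j+W_j$ and $y=b_j+W_j'$, and put
\[
W_{j+1}=W_j\cos t+W_j'\sin t+e_j-\E e_j,\qquad S_{j+1}=S_j\cos t+S_j'\sin t .
\]
The vectors $W_j-S_j$ and $W_j'-S_j'$ are independent and have mean zero. Hence $\|W_{j+1}-S_{j+1}\|\le\|W_j-S_j\|+\|e_j\|$, and so $\|W_J-S_J\|\le\frac1{10}$. Also $\|S_J\|=\sigma_0\le1$.

Unfolding the recursion gives $S_J=\sum c_iY_i$. Here the $Y_i$ are $2^J$ independent copies of $W_0$. The coefficients $c_i\ge0$ are independent of them and satisfy
\[
\E\sum c_i^3=\bigl(\E(\cos^3t+\sin^3t)\bigr)^J=\Bigl(\frac8{3\pi}\Bigr)^J\le\frac1{3000\,n}.
\]
The vector $W_0$ has norm at most $2$ and lies in a fixed subspace of dimension at most $n$. Let $f(w)=D(b_J+w)$. Since $f(W_J)=0$, we have $\E f(S_J)\le\frac1{10}$. Lemma~\ref{lem:sym}, applied conditionally on the $c_i$, gives $\E f(-S_J)\le\frac3{10}$. Taking expectations in Lemma~\ref{lem:opp} with $z=b_J$ and $w=S_J$, we obtain $D(b_J)\le\frac12+\frac1{10}+\frac3{10}=\frac9{10}$. This is less than the stated bound.
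\end{proof}

\subsection{The Extension Theorem}

\begin{theorem}[Extension of Maps]\label{thm:ext}
Let $X\subset\R^N$ be a nonempty compact set satisfying \eqref{eq:hyp}. Let $M$ be a compact metric space of covering dimension at most $n$, and let $A\subseteq M$ be closed. Then every continuous map $A\to X$ extends to a continuous map $M\to X$. In particular, $X$ is $(n-1)$-connected, and $X$ is contractible if $N\le n$.
\end{theorem}

\begin{proof}
Choose $\kappa>1$ with $\theta:=\kappa\sqrt{1-1/(100J)}<1$. We claim that for every continuous $g:M\to\R^N$ there is a continuous $g^+:M\to\R^N$ with
\begin{equation}\label{eq:step}
D\circ g^+\le\theta\,D\circ g\qquad\text{and}\qquad|g^+-g|\le C_J\,D\circ g,
\end{equation}
where $C_J$ does not depend on $g$.

The open set $U=\{D\circ g>0\}$ is covered by the open sets $\{m:|g(m)-s|<\kappa D(g(m))\}$, where $s\in X$. Since $\dim U\le n$, this cover has a subordinate locally finite partition of unity $\{\psi_a\}$ with at most $n+1$ functions nonzero at each point \cite{Engelking}. Let $s_a\in X$ be the point associated with $\psi_a$. For $m\in U$, let $\nu_m$ be the measure that places mass $\psi_a(m)$ at $s_a$, and put $g^+(m)=b(\Phi^J\nu_m)$. Outside $U$ put $g^+=g$.

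The first inequality in \eqref{eq:step} is Lemma~\ref{lem:contract} with $r=\kappa D(g(m))$. The second follows by applying $J$ times the bound on the support of $\Phi\nu$. The map $g^+$ is continuous on $U$ because $\Phi$ is continuous, and at the other points by the second inequality. This proves the claim.

Extend the given map to $g_0:M\to\R^N$ by Tietze's theorem, and let $g_{k+1}=g_k^+$. By \eqref{eq:step}, the maps $g_k$ agree on $A$ and converge uniformly to a map into $X$.

Taking $(M,A)$ to be a disk of dimension at most $n$ and its boundary shows that $X$ is $(n-1)$-connected. If $N\le n$, take $A=X$ and let $M$ be a ball of $\R^N$ containing it. Then $X$ is a retract of a ball.
\end{proof}

With $n=N$, this gives the lower bound in \eqref{eq:main}.

\section{Sharpness of Gromov's Constant}\label{sec:upper}

Let $\mathbb S_+=\{x\in\R^n:x\ge0,\ |x|=1\}$. Squaring the coordinates identifies $\mathbb S_+$ with the simplex of probability vectors. Pairs of probability vectors with disjoint supports form a sphere, the classical deleted product of the simplex. Our example is a neighborhood of this sphere. It consists of the pairs $(x,q)$ for which half of the mass of $x$ lies on coordinates where $x_i$ is much larger than $q_i$. Three features keep its distortion small:
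\begin{itemize}
\item The meaning of ``much larger'' is spread over many scales, so interpolation in $x$ loses little of this mass.
\item The loss can be repaired cheaply, on a single coordinate where $q$ is tiny.
\item The second factor is magnified, so that changes in $q$ matter little on the scale of $x$.
\end{itemize}

\subsection{The Space and Its Homotopy Type}

Assume that $n$ is large. In this section we put
\[
J=\tfrac1{28}\log n,\qquad L=e^{5J}.
\]
Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$, $\chi'>0$ on $(1,2)$ and $\chi=1$ on $[2,\infty)$. For $a,b\ge0$ let
\[
h(a,b)=a^2\,\chi\Bigl(\frac{\log(a/b)}J\Bigr),\qquad\text{with }h(a,0)=a^2\text{ and }h(0,b)=0 .
\]
Define $F(x,q)=\sum_ih(x_i,q_i)$ and
\[
X_n=\bigl\{(x,Lq):x,q\in\mathbb S_+,\ F(x,q)\ge\tfrac12\bigr\}\subset\R^{2n}.
\]
Given $(x,q)$, we write $w_i$ and $w_i'$ for the values of $\chi$ and $\chi'$ at $\log(x_i/q_i)/J$. Both are taken to be zero if $x_i=0$, and $(w_i,w_i')=(1,0)$ if $q_i=0<x_i$. Thus $F=\sum x_i^2w_i$.

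The function $h$ is homogeneous of degree two. Outside the sector $e^J\le a/b\le e^{2J}$ it equals $0$ or $a^2$, and inside the sector its second derivatives are at most $Ce^{4J}$ in absolute value. Therefore
\begin{equation}\label{eq:C11}
\nabla F\text{ is $Ce^{4J}$-Lipschitz on $[0,\infty)^{2n}$ and vanishes at the origin.}
\end{equation}
In particular $X_n$ is compact.

\begin{lemma}[Homotopy Type]\label{lem:type}
The space $X_n$ is homotopy equivalent to $S^{n-2}$.
\end{lemma}

\begin{proof}
Write $P_i=x_i^2$ and $Q_i=q_i^2$. The pairs with disjoint supports have $F=1$. The map $(P,Q)\mapsto P-Q$ identifies them with the $(n-2)$-sphere $\{v:\sum v_i=0,\ \sum|v_i|=2\}$.

Let $R=\min(P,Q)$ coordinatewise. On $X_n$ we have $P\ne Q$, so $\sum R_i<1$. For $s\in[0,1]$ put
\[
P^s=\frac{P-sR}{1-s\sum R_i},\qquad Q^s=\frac{Q-sR}{1-s\sum R_i}.
\]
This is a deformation retraction onto the sphere, provided that it stays in $X_n$. If $w_i>0$, then $P_i>Q_i$, and so $P_i^s/Q_i^s\ge P_i/Q_i$. The value of $F$ at time $s$ is therefore at least $\sum P_i^sw_i$. On the support of $P$, both $w_i$ and $P_i^s/P_i$ are nondecreasing functions of $P_i/Q_i$. Chebyshev's sum inequality for the measure $P$ gives $\sum P_i^sw_i\ge\sum P_iw_i\ge\frac12$.
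\end{proof}

\subsection{Short Paths}

For $u,v\in[0,1]^n$ and $\tau\in[0,\frac12]$, let $T_\tau$ be the self-map of $\mathbb S_+\times\mathbb S_+$ that multiplies $x_i$ by $1+\tau u_i$, multiplies $q_i$ by $1-\tau v_i$, and normalizes both vectors. On each factor it is $(1+C\tau)$-Lipschitz and moves points by at most $C\tau$. Its first and second derivatives in $(x,q,\tau)$ have norm at most $C$.

\begin{lemma}[Direction of Ascent]\label{lem:ascent}
If $\frac12\le F(x,q)\le\frac35$, then $u$ and $v$ can be chosen so that $\frac{d}{d\tau}F(T_\tau(x,q))\ge c/J$ at $\tau=0$.
\end{lemma}

\begin{proof}
Let $V=\sum x_i^2(w_i-F)^2$. If $V\ge\frac1{100}$, take $u=w$ and $v=0$. Then $\log x_i$ changes at rate $w_i-F$, so the derivative is
\[
\sum x_i^2(2w_i+w_i'/J)(w_i-F)\ge2V-C/J\ge\tfrac1{100}.
\]
If $V<\frac1{100}$, take $u=0$ and let $v$ be the indicator of $A=\{i:w_i>0\}$. On $A$ we have $q_i\le e^{-J}x_i$, and off $A$ we have $w_i'=0$. The derivative is
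\[
\frac1J\Bigl(1-\sum_{i\in A}q_i^2\Bigr)\sum_ix_i^2w_i'\ \ge\ \frac1{2J}\sum_ix_i^2w_i' .
\]
The indices with $|w_i-F|\le\frac15$ carry at least $\frac34$ of the mass $\sum x_i^2$. For them $w_i\in[\frac3{10},\frac45]$, and hence $w_i'\ge c$.
\end{proof}

\begin{lemma}[Loss under Interpolation]\label{lem:loss}
Let $x,y,q\in\mathbb S_+$ and $t\in[0,\frac\pi2]$. Put $\lambda=\sin^2t$, and define $z\in\mathbb S_+$ by $z_i^2=(1-\lambda)x_i^2+\lambda y_i^2$. Then
\[
F(z,q)\ge(1-\lambda)F(x,q)+\lambda F(y,q)-\frac CJ\,|x-y|^2(\sin2t)^{3/2}.
\]
\end{lemma}

\begin{proof}
For fixed $b$, the function $\Theta(P)=h(\sqrt P,b)$ satisfies $P\,\Theta''(P)\le C/J$. So $\Theta(P)-(C/J)P\log P$ is concave. It therefore suffices to show, for $P,P'\ge0$ and $M=(1-\lambda)P+\lambda P'$, that
\[
\Delta:=(1-\lambda)P\log P+\lambda P'\log P'-M\log M\le C\bigl(\lambda(1-\lambda)\bigr)^{3/4}\bigl(\sqrt P-\sqrt{P'}\bigr)^2 .
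\]
By symmetry, assume $P\ge P'$ and $P>0$. If $P\le2P'$, Taylor's theorem gives $\Delta\le\lambda(1-\lambda)(P-P')^2/(2P')$, which is enough. If $P>2P'$, then $P\le C(\sqrt P-\sqrt{P'})^2$. In this case the inequalities $M\ge(1-\lambda)P$ and $M\ge\lambda P'$ give
\[
\Delta=(1-\lambda)P\log\frac PM+\lambda P'\log\frac{P'}M\le P\Bigl((1-\lambda)\log\frac1{1-\lambda}+\lambda\log\frac1\lambda\Bigr).
\]
The last factor is at most $C(\lambda(1-\lambda))^{3/4}$.
\end{proof}

\begin{theorem}[Homotopy Spheres of Small Distortion]\label{thm:sharp}
For all large $n$, the compact set $X_n\subset\R^{2n}$ is homotopy equivalent to $S^{n-2}$ and satisfies $\delta(X_n)\le\ds+C/\log n$.
\end{theorem}

\begin{proof}
The homotopy type is given by Lemma~\ref{lem:type}. Let $(x,Lq)$ and $(y,Lr)$ be points of $X_n$ at distance $d>0$. By Lemma~\ref{lem:gaps}, it suffices to find a path in $X_n$ of length at most $(\ds+C/J)d$ whose ends are within $Cd/J$ of these points.

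For $t\in[0,\frac\pi2]$ let $\lambda=\sin^2t$ and $q_\lambda=(1-\lambda)q+\lambda r$. Then $q(t)=q_\lambda/|q_\lambda|$ traces the great circle arc from $q$ to $r$. Choose $j$ with $q_j^2+r_j^2\le2/n$. Since $|q_\lambda|^2\ge\frac12$,
\begin{equation}\label{eq:spare}
q_j(t)\le2/\sqrt n=2e^{-14J}\quad\text{for all }t .
\end{equation}

\emph{Case 1: $d>J$.} Let $\mathbf e_j$ be the $j$-th basis vector. By \eqref{eq:spare}, $F(\mathbf e_j,q(t))=1$, so the path $(\mathbf e_j,Lq(t))$ lies in $X_n$. The angle between $q$ and $r$ is at most $\frac\pi2$, so the path has length at most $\ds L|q-r|\le\ds d$. Its ends are within $\sqrt2\le\sqrt2\,d/J$ of the given points.

\emph{Case 2: $d<e^{-11J}$.} Let $p(t)\in\mathbb S_+\times\mathbb S_+$ be obtained from the segment between $(x,q)$ and $(y,r)$ by normalizing both components. If $F(x,q)>\frac35$, then $F(p(t))\ge\frac12$ by \eqref{eq:C11}, and we use $p$.

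Otherwise \eqref{eq:C11} gives $F(p(t))\ge\frac12-Ce^{4J}d^2$. Take $u,v$ from Lemma~\ref{lem:ascent} at $(x,q)$, and let $\tau_0=e^{5J}d^2$. By \eqref{eq:C11} again, for $0\le\tau\le\tau_0$,
\[
\frac{\partial}{\partial\tau}F(T_\tau p(t))\ge\frac cJ-Ce^{4J}(d+\tau_0)\ge\frac c{2J}.
\]
Hence $F(T_{\tau_0}p(t))\ge\frac12$, and we use $T_{\tau_0}p$. After the second factor is multiplied by $L$, either path has length at most $(1+C\tau_0)(1+d^2)d\le\ds d$. Its ends are within $CL\tau_0\le Ce^{-J}d$ of the given points.

\emph{Case 3: $e^{-11J}\le d\le J$.} Let $z(t)$ be as in Lemma~\ref{lem:loss}. We first estimate $F(z(t),q(t))$. Expand $F(x,q_\lambda)$ about $(x,q)$ and $F(y,q_\lambda)$ about $(y,r)$, and add the results with weights $1-\lambda$ and $\lambda$. The linear terms combine to
\[
\lambda(1-\lambda)\ip{\nabla_qF(x,q)-\nabla_qF(y,r)}{r-q}.
\]
Also $|q(t)-q_\lambda|\le|q-r|^2$ and $|q-r|\le d/L$. So \eqref{eq:C11} gives
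\[
(1-\lambda)F(x,q(t))+\lambda F(y,q(t))\ge\tfrac12-Ce^{4J}\bigl(|x-y|+|q-r|\bigr)|q-r|\ge\tfrac12-Ce^{-J}d^2 .
\]
By Lemma~\ref{lem:loss}, there is an absolute constant $C_1$ such that
\[
F(z(t),q(t))\ge\tfrac12-g(t),\qquad g(t)=\frac{C_1}J|x-y|^2(\sin2t)^{3/2}+C_1e^{-J}d^2 .
\]

We repair this loss on the coordinate $j$. Put
\[
\alpha(t)=2\sqrt{C_1/J}\,|x-y|(\sin2t)^{3/4}+d/J^2 .
\]
For large $J$ we have $\alpha^2\ge4g$ and $\alpha\le\frac12$, and \eqref{eq:spare} gives $\alpha(t)\ge e^{2J}q_j(t)$. Define $\tilde z(t)\in\mathbb S_+$ by
\[
\tilde z_i^{\,2}=(1-\alpha^2)z_i^2\quad(i\ne j),\qquad\tilde z_j^{\,2}=(1-\alpha^2)z_j^2+\alpha^2 .
\]
At $(\tilde z(t),q(t))$ the weight $w_j$ equals $1$. Each other weight is at most $C\alpha^2/J$ below its value at $(z(t),q(t))$. Therefore
\[
F(\tilde z(t),q(t))\ge(1-\alpha^2)\bigl(\tfrac12-g\bigr)+\alpha^2-C\alpha^2/J\ge\tfrac12-g+\tfrac14\alpha^2\ge\tfrac12 ,
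\]
and the path $(\tilde z(t),Lq(t))$ lies in $X_n$.

It remains to measure this path. The curve $\tilde z$ is the image of $(\sqrt{1-\alpha^2}\,z,\alpha)\in\R^{n+1}$ under the $1$-Lipschitz map that replaces the $j$-th and last coordinates by their Euclidean norm. So its ends are within $2d/J^2$ of $x$ and $y$. Since $|z|=1$, we also get $|\tilde z'|^2\le|z'|^2+\alpha'^2/(1-\alpha^2)$. The derivative of $(\sin2t)^{3/4}$ is square integrable. By Lemma~\ref{lem:mix}, the energy of $\tilde z$ is thus at most $(\frac\pi4+C/J)|x-y|^2$.

The speed of $q(t)$ is at most $|q-r|\sin(2t)/|q_\lambda|$, and $|q_\lambda|^2\ge1-J^2/L^2$. So the energy of $Lq(t)$ is at most $(\frac\pi4+C/J)L^2|q-r|^2$. The whole path has energy at most $(\frac\pi4+C/J)d^2$ on an interval of length $\frac\pi2$. Its length is at most $(\ds+C/J)d$.
\end{proof}

Taking $n=\lfloor N/2\rfloor$ gives the upper bound in \eqref{eq:main} for large $N$. A round circle covers the remaining $N\ge2$ after $C$ is enlarged.

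\section{Embedded Spheres}\label{sec:spheres}

The sets $X_n$ are spheres only up to homotopy. We now turn to embedded spheres of codimension one.

\subsection{A Rounded Simplex}

The distortion of the boundary of a regular simplex comes from its nearly right dihedral angles. We round them off. A path on the rounded surface can then take a shortcut by leaning toward a third facet. In the next lemma, the coordinate $\ell$ records how far it leans.

\begin{lemma}[Planar Paths]\label{lem:planar}
For all $a,b\in\R$ there is a path $(z,\ell):[0,1]\to\R^2$ from $(a,0)$ to $(b,0)$, of energy at most $1.68(a-b)^2$, such that
\[
z_+^2+\ell^2\ge a_+^2\cos^2\tfrac{\pi t}2+b_+^2\sin^2\tfrac{\pi t}2 .
\]
\end{lemma}

\begin{proof}
If $a,b\le0$, use the segment. If $a,b\ge0$, take $\ell=0$ and reparametrize the path of Lemma~\ref{lem:mix}; the energy is $\frac{\pi^2}8(a-b)^2$. By symmetry and scaling, the remaining case is $a=1$ and $b=-s<0$.

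Put $R(t)=\cos\frac{\pi t}2$, $u=s/(2+s)$ and $t_0=1-u$. On $[0,t_0]$ take
\[
(z,\ell)=(R\cos\varphi,R\sin\varphi),\qquad\varphi(t)=\frac\pi2\cdot\frac{\tan(\pi t/2)}{\tan(\pi t_0/2)} .
\]
On $[t_0,1]$ take $\ell=R$, and let $z$ decrease linearly from $0$ to $-s$. The required inequality holds, and the energy is
\[
\frac{\pi^2}8+\frac{\pi^3}8\tan\frac{\pi u}2+\frac{s^2}u .
\]
The expansion $\tan\frac{\pi u}2=\frac{4u}\pi\sum_{k\ge1}((2k-1)^2-u^2)^{-1}$ gives $\tan\frac{\pi u}2\le\frac\pi2\cdot\frac u{1-u^2}$. With $v=1/(1+s)$, the energy divided by $(1+s)^2$ is therefore at most
\[
1+\Bigl(\frac{\pi^2}8-1\Bigr)v^2+\frac{\pi^4}{64}\,v(1-v^2).
\]
On $[0,1]$ this cubic is largest at $v=0.63\ldots$, where it is less than $1.672$.
\end{proof}

\begin{theorem}[Spheres of Distortion below $\sqrt2$]\label{thm:sphere}
For every sufficiently large $k$ there is a convex body in $\R^{k+1}$ whose boundary has distortion less than $1.3$.
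\end{theorem}

\begin{proof}
Let $\xi=10^{-4}$. Choose an integer $m$ with $\eta:=m^{-1/4}\le\xi^3/10$, and let $n=k+2$ be so large that $0<2m/(n-2m)\le\xi^2$. Let $s_m(z)$ be the sum of the $m$ largest coordinates of $z\in\R^n$. The function $\rho=-m^{-3/4}s_m$ is concave and $\eta$-Lipschitz. In the hyperplane $H=\{\sum z_i=-1\}\cong\R^{k+1}$, consider the convex set
\[
\Omega=\{z\in H:|z_+|\le\rho(z)\}.
\]
The inequality is strict at $(-\frac1n,\dots,-\frac1n)$. On $H$ we have $s_m\ge-m/n$, so $|z_+|$ is bounded on $\Omega$, and hence so is $z$. Thus $\Omega$ is a convex body in $H$, and its boundary is $\{|z_+|=\rho\}$.

Call $z\in H$ \emph{exterior} if $|z_+|\ge\rho(z)$. The nearest-point projection onto $\Omega$ is $1$-Lipschitz and sends exterior points to $\partial\Omega$. Let $x,y\in\partial\Omega$ and $d=|x-y|>0$. We will find an exterior path of length at most $(\sqrt{1.68}+3\xi)d$ whose ends are within $3\xi d$ of $x$ and $y$. After projecting it, Lemma~\ref{lem:gaps} gives
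\[
\delta(\partial\Omega)\le\frac{\sqrt{1.68}+3\xi}{1-6\xi}<1.3 .
\]

Put $r=|x_+|=\rho(x)$. Since $|y_+|=\rho(y)\ge r-\eta d$, we have
\begin{equation}\label{eq:y}
|y_+|^2\ge r^2-2\eta dr .
\end{equation}
Let $B$ consist of the indices of the $m$ largest coordinates of $x$ and those of $y$. As $s_m\le0$ on $\Omega$, it contains every index at which $x$ or $y$ is positive. For a vector $v$ supported on $B$, let $\hat v$ agree with $v$ on $B$, be constant off $B$, and have coordinate sum zero. The choice of $n$ gives $|\hat v-v|\le\xi|v|$.

\emph{Case 1: $d\le\xi r$.} Let $a=x_+/r$. The function $\frac12|z_+|^2$ has the $1$-Lipschitz gradient $z_+$, so $|y_+|^2\le r^2+2r\ip a{y-x}+d^2$. With \eqref{eq:y}, this gives $\ip ay\ge r-(\eta+\xi/2)d$. Translate the segment $[x,y]$ by $\xi d\,\hat a$. Every point $z$ of the translated segment is within $2d$ of $x$ and satisfies
\[
|z_+|\ge\ip az\ge r+(\xi/2-\eta)d\ge r+2\eta d\ge\rho(z).
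\]
So this segment is the desired path.

\emph{Case 2: $d>\xi r$.} The $m$ largest coordinates of $x$ have sum $-m^{3/4}r$, and their positive parts have sum at most $\sqrt m\,r$. Over these indices, the average of $|x_i|$ is therefore at most $3\eta r$, and the average of $|x_i-y_i|$ is at most $\eta d$. So some $j\in B$ has $|x_j|,|y_j|\le4\eta d/\xi\le\xi d/2$.

For $i\in B\setminus\{j\}$, let $(z_i,\ell_i)$ be the path of Lemma~\ref{lem:planar} from $(x_i,0)$ to $(y_i,0)$. Put $z_j=\xi d+(\sum\ell_i^2)^{1/2}$, and interpolate the coordinates off $B$ linearly. This path has energy at most $1.68d^2$ on $[0,1]$. It has the form $(1-t)x+ty+v(t)$, where $v$ is supported on $B$, has length at most $3d$, and satisfies $|v(0)|,|v(1)|\le\frac32\xi d$.

Now let $\gamma(t)=(1-t)x+ty+\hat v(t)$. It lies in $H$ and has the required length and ends. It stays within $2d$ of $x$, so $\rho(\gamma)\le r+2\eta d$. Using the coordinates in $B$, then \eqref{eq:y}, and finally $r<d/\xi$ and $\eta\le\xi^3/10$, we get
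\[
|\gamma_+|^2\ge\min\{|x_+|^2,|y_+|^2\}-\tfrac14\xi^2d^2+\xi^2d^2\ge r^2-2\eta dr+\tfrac34\xi^2d^2\ge(r+2\eta d)^2 .
\]
Hence $\gamma$ is exterior.
\end{proof}

\subsection{Lower Bounds in Codimension One}

The classical bound $\ds$ for a set that separates $\R^N$ uses two contact points of a largest enclosed ball; see \cite[Proposition 3]{BSZ}. One can do better by also using points off that ball.

\begin{theorem}[Separating Sets]\label{thm:sep}
Let $N\ge2$, and let $X\subset\R^N$ be a compact set whose complement has a bounded component. Then
\[
\delta(X)\ge\tfrac12\sqrt{2\pi-1}>1.149 .
\]
If $X$ is the boundary of a convex body, then $\delta(X)\ge(4+\pi)/(4\sqrt2)>1.262$.
\end{theorem}

\begin{proof}
We may assume $\delta(X)<\infty$. Let $U$ be a bounded component of the complement, and let $E=\R^N\setminus U$. A segment with ends in $E$ that meets $U$ also meets $X$. Its part between the first and last points of $X$ can be replaced by a shortest path in $X$. Hence $\delta(E)\le\delta(X)$. Normalize so that the open unit ball about the origin is a largest ball in $U$, and let $v\in E$ be a unit vector.

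By maximality, the closed unit ball about $-v$ contains a point $x\in E$. Let $a=-\ip xv\ge0$. Then $|x-v|^2=|x+v|^2+4a\le1+4a$. A path in $E$ from $v$ to $x$ meets the hyperplane $v^\perp$. Radial projection to the unit sphere shows that it has length at least $\frac\pi2$ before doing so, and it has length at least $a$ afterwards. By the inequality of arithmetic and geometric means,
\[
\delta(E)\ge\frac{(\frac\pi2-\frac14)+(a+\frac14)}{\sqrt{1+4a}}\ge\sqrt{\frac\pi2-\frac14}=\tfrac12\sqrt{2\pi-1}.
\]

Now let $U$ be convex. The origin lies in the convex hull of the unit vectors in $E$, since otherwise the ball could be moved and enlarged. So there is a unit vector $w\in E$ with $\ip vw\le0$. In a plane containing both, write $v,w=(\pm\sin\beta,\cos\beta)$ with $\frac\pi4\le\beta\le\frac\pi2$. The points $(\pm1/\sin\beta,0)$ lie on the supporting hyperplanes at $v$ and $w$, and hence in $E$. A shortest path between them that avoids the open unit ball consists of two tangent segments and an arc, of total length $2\cot\beta+2\beta$. Thus $\delta(E)\ge\cos\beta+\beta\sin\beta$. This expression increases with $\beta$ and equals $(4+\pi)/(4\sqrt2)$ at $\beta=\frac\pi4$.
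\end{proof}

\begin{corollary}[Dependence on Codimension]\label{cor:codim}
For all large $k$, the infimum of the distortions of compact sets homotopy equivalent to $S^k$ is greater than $1.149$ in $\R^{k+1}$ and less than $1.111$ in $\R^{2k+4}$.
\end{corollary}

\begin{proof}
Such a set has nonzero \v Cech cohomology in degree $k$. In $\R^{k+1}$ its complement is therefore disconnected, by Alexander duality. Apply Theorems~\ref{thm:sep} and~\ref{thm:sharp}.
\end{proof}

\section{Discussion}

We have shown that $\pi/(2\sqrt2)$ is the exact dimension-free threshold below which distortion forces contractibility. We have not determined the exact rate in \eqref{eq:main}. In terms of dimension, our bounds say that a non-contractible compact set of distortion $\ds+\varepsilon$ first appears between dimension $\exp(c/\sqrt\varepsilon)$ and dimension $\exp(C/\varepsilon)$. The square root arises in Lemma~\ref{lem:contract}, where the errors of successive averages are allowed to point in the same direction. We do not know whether a set of small distortion can behave in this way.

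For embedded spheres, the first two questions of \cite{BSZ} remain open as posed. In high dimensions the least distortion lies between $1.262$ and $1.3$ for convex hypersurfaces, and between $1.149$ and $1.3$ for all spheres of codimension one. The sets $X_n$ have about twice the dimension of the spheres onto which they retract, and our paths use this extra room. It would be interesting to know whether closed manifolds, in any codimension, can have distortion arbitrarily close to $\ds$.

\begin{thebibliography}{99}

\bibitem{Gromov} M.~Gromov, \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}, with appendices by M.~Katz, P.~Pansu and S.~Semmes, Progress in Mathematics 152 (Birkh\"auser, 1999).

\bibitem{FKMW} B.~T. Fasy, R.~Komendarczyk, S.~Majhi and C.~Wenk, On the reconstruction of geodesic subspaces of $\R^N$, \emph{Internat. J. Comput. Geom. Appl.} \textbf{32} (2022); arXiv:1810.10144.

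\bibitem{BSZ} S.~Baader, L.~Studer and R.~Z\"ust, Distortion of spheres and surfaces in space, arXiv:1904.07824 (2019).

\bibitem{Pardon} J.~Pardon, On the distortion of knots on embedded surfaces, \emph{Ann. of Math.} \textbf{174} (2011) 637--646.

\bibitem{Filling} M.~Gromov, Filling Riemannian manifolds, \emph{J. Differential Geom.} \textbf{18} (1983) 1--147.

\bibitem{KMT} R.~Komendarczyk, S.~Majhi and W.~Tran, Topological stability and Latschev-type reconstruction theorems for spaces of curvature bounded above, arXiv:2406.04259 (2024).

\bibitem{AAF} M.~Adamaszek, H.~Adams and F.~Frick, Metric reconstruction via optimal transport, \emph{SIAM J. Appl. Algebra Geom.} \textbf{2} (2018) 597--619.

\bibitem{Kac} M.~Kac, Foundations of kinetic theory, in \emph{Proc. Third Berkeley Symposium on Mathematical Statistics and Probability}, vol.~III (1956) 171--197.

\bibitem{Tanaka} H.~Tanaka, An inequality for a functional of probability distributions and its application to Kac's one-dimensional model of a Maxwellian gas, \emph{Z. Wahrsch. Verw. Gebiete} \textbf{27} (1973) 47--52.

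\bibitem{Lindeberg} J.~W. Lindeberg, Eine neue Herleitung des Exponentialgesetzes in der Wahrscheinlichkeitsrechnung, \emph{Math. Z.} \textbf{15} (1922) 211--225.

\bibitem{Engelking} R.~Engelking, \emph{Dimension Theory} (North-Holland, 1978).

\end{thebibliography}
\end{document}
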